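\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\sC}{{\mathcal C}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\wt}{\widetilde}
\newcommand{\bp}{{\bf p}}
\newcommand{\bb}{{\bf b}}
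\newcommand{\Sym}{{\rm Sym}}

\title[Moduli of hyperplane sections]{Recovering a projective manifold from the moduli of its hyperplane sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hwang showed that a family of free submanifolds without vector fields, together with their first-order neighborhoods, determines the germ of the ambient manifold. He asked whether, for hyperplane sections of a K3 surface, the abstract curves alone determine the surface. We answer this affirmatively in every genus and for every Picard group, and we show that the phenomenon is general. Two non-uniruled projective manifolds of dimension at least 3 whose hyperplane sections have the same birational types are projectively equivalent. A smooth hypersurface of degree at least 4 and dimension at least 2 is determined by the projective classes of its hyperplane sections. In each case, every equivalence defined on a very general hyperplane section extends to the ambient manifolds.
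\end{abstract}

\maketitle

\noindent {\sc Keywords.} hyperplane section, Torelli theorem, non-uniruled manifold, K3 surface, hypersurface

\noindent {\sc MSC2020 Classification.} 14D22, 14J28, 14J70, 14E05, 32C22

\section{Introduction}

All varieties are defined over $\C$. A projective manifold $X \subset \BP^N$ is connected and is not contained in a hyperplane. It need not be linearly normal. Its hyperplane sections are parametrized by the dual projective space, denoted by $\sK$. A property holds for a very general member of $\sK$ if it holds outside countably many proper subvarieties.

Nirenberg and Spencer \cite{NS} asked how much of the infinitesimal neighborhoods of a positively embedded submanifold is needed to recover the germ of the embedding. Hwang \cite{Hw} posed this problem for families of submanifolds. He proved that the neighborhoods of order 1 suffice for a family of free submanifolds without vector fields. At order 0 the embeddings are forgotten, and only a family of abstract manifolds remains. For hyperplane sections, this is the following Torelli problem.

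\begin{question}\label{q.main}
Is a projective manifold $X \subset \BP^N$ determined, up to projective equivalence, by the set of isomorphism classes of its smooth hyperplane sections?
\end{question}

The case of linearly normal K3 surfaces $X \subset \BP^g$ is Question 1.9 of \cite{Hw}. For many K3 surfaces, a single curve already determines $X$. This goes back to Ciliberto, Lopez and Miranda \cite{CLM}, and was developed further in \cite{CDS}, \cite{Fe} and \cite{CLW}. These results need $g \geq 11$ and a restriction on the Picard group or on the Clifford index. See \cite{FG} for the present state of the subject. For small $g$, a curve lying on one K3 surface lies on infinitely many, so the whole family has to be used.

Another line of work concerns a single $X$ and asks whether the moduli map of its hyperplane sections is generically finite. This question was raised for hypersurfaces in \cite{HMP}. Affirmative answers were obtained for K3 surfaces in \cite{DH} and \cite{Ba}, for large classes of manifolds with $p_g>0$ in \cite{Be2} and \cite{BP}, and for hypersurfaces of degree at least 4 in \cite{BMMN}. These results do not compare two manifolds, and they do not identify the fibers of the moduli map. We do not use them.

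Question \ref{q.main} has a negative answer for some uniruled manifolds (Example \ref{e.cubic}). Our main result is that in dimension at least 3 there is no other exception, and that even the function fields of the sections are enough.

\begin{definition}\label{d.occur}
We say that {\em the sections of $X$ occur in $\wt{X}$} if every member of some nonempty Euclidean open subset of $\sK$ is birational to a smooth hyperplane section of $\wt{X}$.
\end{definition}

\begin{theorem}\label{t.main}
Let $X \subset \BP^N$ and $\wt{X} \subset \BP^{\wt{N}}$ be non-uniruled projective manifolds of dimension $n \geq 3$. Assume that the sections of each occur in the other. Then $N = \wt{N}$, and $X$ and $\wt{X}$ are projectively equivalent. Moreover, every birational map from a very general hyperplane section of $X$ to a smooth hyperplane section of $\wt{X}$ is the restriction of a projective equivalence $X \to \wt{X}$.
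\end{theorem}

The assumption is needed in both directions (Example \ref{e.double}). In the next two theorems, one direction is enough. The first of them answers Hwang's question.

\begin{theorem}\label{t.K3}
Let $X, \wt{X} \subset \BP^g$, $g \geq 3$, be linearly normal smooth K3 surfaces. If the sections of $X$ occur in $\wt{X}$, then $X$ and $\wt{X}$ are projectively equivalent. Moreover, every isomorphism from a very general hyperplane section of $X$ to a hyperplane section of $\wt{X}$ is the restriction of a projective equivalence $X \to \wt{X}$.
\end{theorem}

\begin{theorem}\label{t.hyp}
Let $X, \wt{X} \subset \BP^N$, $N \geq 3$, be smooth hypersurfaces of degree $d \geq 4$. Assume that every member of some nonempty Euclidean open subset of $\sK$ is projectively equivalent to a hyperplane section of $\wt{X}$. Then $X$ and $\wt{X}$ are projectively equivalent. Moreover, every projective equivalence from a very general hyperplane section of $X$ to a hyperplane section of $\wt{X}$ extends to a projective equivalence $X \to \wt{X}$.
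\end{theorem}

Theorem \ref{t.hyp} includes Fano hypersurfaces. Taking $\wt{X} = X$ in the three theorems, we obtain the fibers of the moduli map.

\begin{corollary}\label{c.inj}
Let $X$ be as in Theorem \ref{t.main}, \ref{t.K3} or \ref{t.hyp}, and let $A$ be a very general hyperplane section. The smooth hyperplane sections that are equivalent to $A$, in the sense of the respective theorem, are exactly the images of $A$ under the projective automorphisms of $X$.
\end{corollary}

We do not settle Question \ref{q.main} for the remaining non-uniruled surfaces, nor for cubic hypersurfaces of dimension at least 4.

The three proofs have the same starting point. After a generically finite base change, the universal hyperplane section of $X$ maps rationally to $\wt{X}$. As in Section 3 of \cite{Hw}, we have to show that this map is constant on the fibers of the projection to $X$. There, the first-order neighborhoods provide this. Here we use the singular hyperplane sections instead.

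For Theorem \ref{t.main}, we compare the determinants of two bundles of pluricanonical forms over a general net, in the manner of the Noether-Fano inequality. The argument uses that all members of the net have canonical singularities, which fails when $n=2$. For Theorem \ref{t.hyp}, we adapt the weight argument that proves the separatedness of moduli of hypersurfaces (see \cite{Bn}). For Theorem \ref{t.K3}, we show that the symplectic form of $\wt{X}$ pulls back to a multiple of that of $X$. This is a statement of the type of Nori's connectivity theorem \cite{No}, but in a range where no assumption of high degree is available.

Section 2 sets up the base change and gives the two examples. Theorem \ref{t.main} is proved in Section 3. Theorem \ref{t.hyp}, which contains the case $g=3$ of Theorem \ref{t.K3}, is proved in Section 4. Section 5 studies holomorphic 2-forms on families of curves on K3 surfaces, and Section 6 completes the proof of Theorem \ref{t.K3}.

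\section{Correspondences between hyperplane sections and two examples}

Let $X \subset \BP^N$ have dimension $n \geq 2$. Write $L = \sO_X(1)$. Let $A_t$ be the hyperplane section given by $t \in \sK$, and let $\sU \subset X \times \sK$ be the universal family. For $x \in \BP^N$, let $\sK_x \subset \sK$ be the set of hyperplanes through $x$. The objects attached to a second manifold $\wt{X}$ of dimension $n$ carry a tilde.

\begin{definition}\label{d.corr}
A {\em correspondence} from $X$ to $\wt{X}$ consists of
\begin{itemize}
\item[(i)] a projective manifold $Z$ with a generically finite surjective morphism $p: Z \to \sK$;
\item[(ii)] a morphism $q: Z \to \wt{\sK}$ such that $\wt{A}_{q(z)}$ is smooth for general $z \in Z$; and
\item[(iii)] a birational map over $Z$ from $\sC := \sU \times_{\sK} Z$ to $\wt{\sC} := \wt{\sU} \times_{\wt{\sK}} Z$.
\end{itemize}
We write $H = p^*\sO(1)$, $\wt{H} = q^*\sO(1)$ and $Z_x = p^{-1}(\sK_x)$. We denote by
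$$\rho: \sC \to Z, \qquad \mu: \sC \to X, \qquad \nu: \sC \dashrightarrow \wt{X}$$
the two projections and the map given by (iii). Thus $Z_x$ is the fiber of $\mu$ over $x \in X$. The correspondence is {\em induced} by a rational map $\phi: X \dashrightarrow \wt{X}$ if $\nu = \phi \circ \mu$.
\end{definition}

In the setting of Theorem \ref{t.hyp}, we require that (iii) be a projective equivalence on general fibers. In all cases, we are free to replace $Z$ by a generically finite cover.

\begin{lemma}\label{l.exist}
Under the assumptions of Theorem \ref{t.main}, \ref{t.K3} or \ref{t.hyp}, there is a correspondence from $X$ to $\wt{X}$. The theorem follows if every such correspondence is induced by a projective equivalence.
\end{lemma}

\begin{proof}
By the theory of Hilbert schemes, the graphs of the equivalences between smooth sections of $X$ and of $\wt{X}$ are parametrized by countably many irreducible quasi-projective varieties. By Baire's theorem, one of them dominates $\sK$. Also, any equivalence $f$ defined on a very general section belongs to one that dominates $\sK$. Cut this variety by general hypersurfaces of high degree through $f$, then compactify and resolve. We obtain a correspondence such that $f$ is a limit of its general members. If these are restrictions of a projective equivalence, then so is $f$.
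\end{proof}

For a general linear subspace $P \subset \sK$ of positive dimension, $Z_P := p^{-1}(P)$ is a projective manifold by Bertini's theorem. Put $\sC_P = \rho^{-1}(Z_P)$.

\begin{lemma}\label{l.restrict}
Fix $m \geq 2$, and let $P \subset \sK$ be a general linear subspace of dimension $m$. Then the general fibers of $\mu: \sC_P \to X$ are irreducible. If $\nu$ is constant on them for general $P$, then the correspondence is induced by a rational map.
\end{lemma}

\begin{proof}
If $m=2$, then $\sK_x \cap P$ is a general line in $P$ for general $x \in X$, so its inverse image is irreducible. For larger $m$, a general $\sK_x$ does not contain the image of any $p$-exceptional divisor of $Z_P$. So every component of $Z_x \cap Z_P$ dominates $\sK_x \cap P$, and we are reduced to $m=2$. In particular, $Z_x$ is irreducible. A general vector in ${\rm Ker}({\rm d}\mu)$ is tangent to $\sC_P$ for a general $P$. So the assumption implies that $\nu$ is constant on a general $Z_x$.
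\end{proof}

\begin{lemma}\label{l.sing}
Assume that $X$ is not uniruled.
\begin{itemize}
\item[(1)] The singular hyperplane sections form an irreducible divisor in $\sK$. Its general member has a single singular point, which is an ordinary node.
\item[(2)] Outside a subset of codimension at least 3 in $\sK$, hyperplane sections have only isolated singularities of type $A_j$.
\end{itemize}
\end{lemma}

\begin{proof}
The conormal variety $\sN = \{(x,t) : x \in {\rm Sing}(A_t)\}$ is smooth and irreducible of dimension $N-1$. The kernel of the differential of $\sN \to \sK$ at $(x,t)$ is the kernel of the Hessian of $A_t$ at $x$. By biduality, the general fibers of $\sN \to \sK$ are linear spaces. As $X$ is not uniruled, they are points. This gives (1).

The positive-dimensional fibers fill a subset of $\sN$ of dimension at most $N-2$, so their image has dimension at most $N-3$. By Sard's theorem, the same bound holds for the image of the locus where the Hessian has corank at least 2. This gives (2).
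\end{proof}

\begin{example}\label{e.cubic}
A general cubic surface is a hyperplane section of any given smooth cubic threefold \cite{Be1}. So all smooth cubic threefolds have the same general sections. Thus Theorem \ref{t.main} fails for uniruled manifolds, and Theorem \ref{t.hyp} fails for $d=3$, $N=4$.
\end{example}

\begin{example}\label{e.double}
Let $Y$ be a non-uniruled projective manifold, and let $\{b=0\}$ be a smooth quadric section of $Y$. Let $X = \{w^2 = b\}$ be the corresponding double cover, inside the cone over $Y$. The hyperplane section $\{w = s\}$ of $X$ is isomorphic to the quadric section $\{s^2 = b\}$ of $Y$. So the sections of $X$ occur in the second Veronese embedding of $Y$. Thus one direction is not enough in Theorem \ref{t.main}.
\end{example}

\section{Proof of Theorem \ref{t.main}}

In this section, $X$ and $\wt{X}$ are non-uniruled of dimension $n \geq 3$. Their canonical bundles are pseudo-effective \cite{BDPP}, so $J := K_X + L$ and $\wt{J}$ are big. Fix $k \geq 1$ such that $|kJ|$ and $|k\wt{J}|$ define birational maps. Put
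$$c = h^0(X, kJ - L), \qquad r = h^0(X, kJ) - c > 0,$$
and define $\wt{c}$ and $\wt{r}$ in the same way.

\begin{proposition}\label{p.main}
Assume that $(\wt{r}, \wt{c}) \geq (r,c)$ in the lexicographic order, and consider a correspondence from $X$ to $\wt{X}$. Then $(\wt{r}, \wt{c}) = (r,c)$, and the correspondence is induced by a birational map.
\end{proposition}

We use the theorem of Hacon and McKernan \cite{HM} that the fibers of a resolution of a variety with canonical singularities are rationally chain connected.

\begin{lemma}\label{l.R}
There is an effective divisor $R$ on $X$ such that, for general $z \in Z$, the Jacobian divisor of $f_z: A_{p(z)} \dashrightarrow \wt{A}_{q(z)}$ is the restriction of $R$. Every section of $jJ$, $j \geq 1$, vanishes on $jR$. In particular, $J-R$ is big.
\end{lemma}

\begin{proof}
The components of the Jacobian divisor are contracted by $f_z$, hence ruled. They cannot sweep out $X$, so they lie in a fixed divisor of $X$. A prime divisor of $X$ has dimension at least 2, so its general hyperplane section is irreducible and reduced. This defines $R$. Every $j$-canonical form on $A_{p(z)}$ is pulled back from $\wt{A}_{q(z)}$, so it vanishes on the restriction of $jR$. Since $J$ restricts to the canonical bundle of $A_{p(z)}$, the rest follows.
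\end{proof}

Let $P \subset \sK$ be a general plane, and let $S = Z_P$. By Lemma \ref{l.sing}, every fiber of $\rho: \sC_P \to S$ has only isolated singularities of type $A_j$. These fibers are connected of dimension at least 2, so they are normal and irreducible, with rational singularities. By Elkik's theorem \cite{El}, the total space $\sC_P$ has rational singularities too. Being Gorenstein, it has canonical singularities.

The domain of $\nu$ in $\sC_P$ has a complement of codimension at least 2. By adjunction, $\nu^*\wt{J}$ and $\mu^*(J-R)$ agree on the generic fiber of $\rho$. Since all fibers of $\rho$ are reduced and irreducible, every vertical divisor is pulled back from $S$. Hence there is a divisor $\Theta$ on $S$ such that
\begin{equation}\label{e.Theta}
\nu^*(k\wt{J}) \sim \mu^*(k(J-R)) + \rho^*\Theta
\end{equation}
on the domain of $\nu$.

\begin{lemma}\label{l.Theta}
There is a rational number $\epsilon \geq 0$ such that $\Theta - \epsilon H$ is $\Q$-linearly equivalent to an effective divisor. We can take $\epsilon > 0$ unless $(\wt{r}, \wt{c}) = (r,c)$.
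\end{lemma}

\begin{proof}
Let $\sF = \rho_*\mu^*(kJ)$. Define $\sG$ by
$$0 \to H^0(X, kJ-L) \otimes \sO_S(-H) \to H^0(X, kJ) \otimes \sO_S \to \sG \to 0,$$
where the first map is multiplication by the equation of $\sC_P \subset X \times S$. Then $\sG$ is a globally generated vector bundle of rank $r$ and determinant $cH$. There is an exact sequence
\begin{equation}\label{e.F}
0 \to \sG \to \sF \to H^1(X, kJ-L) \otimes \sO_S(-H).
\end{equation}
Define $\wt{\sG} \subset \wt{\sF}$ on $S$ in the same way, using $q$.

Pull back the sections of $k\wt{J}$ by $\nu$ and multiply them by the equation of $kR$. By (\ref{e.Theta}) and the normality of $\sC_P$, we get a map $H^0(\wt{X}, k\wt{J}) \otimes \sO_S \to \sF(\Theta)$. At the generic point, its kernel consists of the sections vanishing on $\wt{A}_{q(z)}$. As $\sF$ is torsion-free, we obtain an injection $\alpha: \wt{\sG} \to \sF(\Theta)$.

Suppose that the image of $\alpha$ is not contained in $\sG(\Theta)$. Since $\wt{\sG}$ is globally generated, (\ref{e.F}) gives a nonzero section of $\sO_S(\Theta - H)$. So $\epsilon = 1$ works.

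Otherwise $\wt{r} \leq r$. Our assumption then gives $\wt{r} = r$ and $\wt{c} \geq c$. The determinant of $\alpha$ shows that
$$D_1 := r\Theta + cH - \wt{c}\wt{H}$$
is linearly equivalent to an effective divisor.

We now go in the opposite direction. By adjunction, $\sF(kH)$ and $\wt{\sF}(k\wt{H})$ are the direct images of the $k$-th powers of the relative dualizing sheaves of $\sC_P$ and $\wt{\sC}_P$. As $\sC_P$ has canonical singularities, a $k$-canonical form on it, given over an open subset of $S$, is regular on any resolution. It therefore defines a $k$-canonical form on the normalization of $\wt{\sC}_P$, in codimension 1. The dualizing sheaf of this normalization is the conductor ideal times that of the hypersurface $\wt{\sC}_P$. So the form is a section of the $k$-th power of the dualizing sheaf of $\wt{\sC}_P$. This gives an injection
$$\beta: \sF(kH) \to \wt{\sF}(k\wt{H}).$$
At the generic point of $S$, the maps $\alpha$ and $\beta$ are inverse to each other up to a scalar. By (\ref{e.F}) for $\wt{X}$, the quotient $\wt{\sF}/\wt{\sG}$ is torsion-free. Hence $\beta$ sends $\sG(kH)$ into $\wt{\sG}(k\wt{H})$. Its determinant shows that
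$$D_2 := (\wt{c} + kr)\wt{H} - (c + kr)H$$
is linearly equivalent to an effective divisor. Finally,
$$(\wt{c} + kr)D_1 + \wt{c}D_2 = r(\wt{c} + kr)\Theta - kr(\wt{c} - c)H.$$
So $\epsilon = k(\wt{c}-c)/(\wt{c}+kr)$ works.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.main}]
Let $Y$ be the closure of $\nu(\sC_P)$. It is either $\wt{X}$, or a smooth section of $\wt{X}$ birational to a general section of $X$. In the second case it is of general type. So $Y$ is not uniruled, and a very general point $y \in Y$ lies on no rational curve in $Y$.

Take a resolution $\sC' \to \sC_P$ on which $\nu$ becomes a morphism. Its fibers are rationally chain connected. So a fiber that meets the inverse image of $y$ is contained in it, and $\nu$ is regular at the corresponding point of $\sC_P$. Hence the fiber of $\nu$ over $y$ is complete and lies in the domain of $\nu$. It has positive dimension, because $\dim \sC_P = n+1$.

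Let $\Gamma$ be any irreducible complete curve through a very general point of $\sC_P$ that lies in a fiber of $\nu$. By (\ref{e.Theta}),
$$0 = k(J-R) \cdot \mu_*\Gamma + \Theta \cdot \rho_*\Gamma.$$
By Lemma \ref{l.Theta}, the second term is at least $\epsilon H \cdot \rho_*\Gamma \geq 0$. Since $J-R$ is big, the first term is positive unless $\mu(\Gamma)$ is a point. So $\mu(\Gamma)$ is a point. By Lemma \ref{l.restrict}, $\Gamma$ is a whole fiber of $\mu: \sC_P \to X$. Then $H \cdot \rho_*\Gamma > 0$, which forces $\epsilon = 0$. Thus $(\wt{r}, \wt{c}) = (r,c)$.

We have shown that $\mu$ and $\nu$ have the same general fibers on $\sC_P$. By Lemma \ref{l.restrict}, the correspondence is induced by a dominant map $\phi: X \dashrightarrow \wt{X}$.

The divisors $\phi^*(k\wt{J})$ and $k(J-R)$ are linearly equivalent on a general hyperplane section. By the Lefschetz theorem, they are linearly equivalent on $X$. So $\phi^*$ embeds $H^0(\wt{X}, k\wt{J})$ into $H^0(X, k(J-R)) = H^0(X, kJ)$. Both spaces have dimension $r+c$. Hence the birational map defined by $|kJ|$ factors through $\phi$, and $\phi$ is birational.
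\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
By Lemma \ref{l.exist}, there are correspondences in both directions. Proposition \ref{p.main} applies to one of the directions and gives $(\wt{r}, \wt{c}) = (r,c)$. It then applies to every correspondence in either direction.

Let $\phi$ be the birational map inducing a correspondence from $X$ to $\wt{X}$. The strict transform of a general hyperplane section of $X$ is a hyperplane section of $\wt{X}$. So the linear system without fixed components that defines $\phi^{-1}: \wt{X} \dashrightarrow \BP^N$ is a subsystem of $\wt{\sK}$. This means that $\phi^{-1}$ is a linear projection, and $N \leq \wt{N}$. By symmetry, $N = \wt{N}$. Hence $\phi$ is a projective equivalence, and we conclude by Lemma \ref{l.exist}.
\end{proof}

\section{Proof of Theorem \ref{t.hyp}}

Let $X = \{F=0\}$ and $\wt{X} = \{G=0\}$, and fix a correspondence. Let $\sH, \wt{\sH} \subset \C^{N+1} \otimes \sO_Z$ be the bundles of hyperplanes defined by $p$ and $q$. After replacing $Z$ by a cover, the correspondence is given by a rational isomorphism
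$$\psi: \sH \dashrightarrow \wt{\sH} \quad \mbox{with} \quad G \circ \psi = F|_{\sH}.$$

The Gauss map of a smooth hypersurface is finite. So hyperplane sections have isolated singularities. The rank of the Gauss map at a point is the rank of the Hessian of the tangent hyperplane section there. Thus only finitely many sections have a point of multiplicity at least 3. Also, the sections with a singular point whose Hessian has rank 1 form a set of dimension at most 1.

\begin{definition}
Consider a holomorphic arc in $Z$ with parameter $t$, such that $\psi$ is an isomorphism for $t \neq 0$. The arc is {\em bad} if $\psi$ does not extend to an isomorphism at $t=0$. We write $F_0$ and $G_0$ for the restrictions of $F$ and $G$ to the fibers of $\sH$ and $\wt{\sH}$ at $t=0$.
\end{definition}

Along an arc, we can choose frames in which $\psi = {\rm diag}(t^{a_1}, \ldots, t^{a_N})$ with $a_1 \geq \cdots \geq a_N$. Give the variable $x_i$ the weight $a_i$. The identity $G \circ \psi = F$ shows that
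\begin{equation}\label{e.weight}
\mbox{monomials of } F_0 \mbox{ have weight} \leq 0, \quad \mbox{monomials of } G_0 \mbox{ have weight} \geq 0.
\end{equation}

\begin{lemma}\label{l.arc}
For a bad arc, one of the following holds.
\begin{itemize}
\item[(1)] $F_0$ or $G_0$ has a point of multiplicity at least 3.
\item[(2)] $d=4$, $a_1 = -a_N > 0$, and both $F_0$ and $G_0$ have a singular point with Hessian of rank 1.
\end{itemize}
\end{lemma}

\begin{proof}
By symmetry, assume that $a := a_1 = \max |a_i| > 0$. A monomial divisible by $x_1^{d-2}$ has weight at least $(d-4)a \geq 0$. Equality to $0$ requires that $d=4$ and that the monomial be $x_1^2x_ix_j$ with $a_i = a_j = -a$. So the first coordinate point has multiplicity at least 3 on $F_0$, unless $d=4$ and $a_N = -a$.

In that case, $F_0$ is singular along the span of the coordinate points of weight $a$, and $G_0$ is singular along the span of those of weight $-a$. As the singularities are isolated, each of the weights $\pm a$ occurs once. So the quadratic part of $F_0$ at the first coordinate point is a multiple of $x_N^2$. Similarly, that of $G_0$ at the last coordinate point is a multiple of $x_1^2$.
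\end{proof}

\begin{lemma}\label{l.dimq}
We have $\dim q(Z) \geq 2$.
\end{lemma}

\begin{proof}
Otherwise, a component $T$ of a general fiber of $q$ has $\dim p(T) \geq N-1 \geq 2$. So $p(T)$ meets the dual hypersurface of $X$ in infinitely many points. Hence $T$ contains an arc for which $G_0$ is smooth, while $F_0$ is singular with no point of multiplicity at least 3. This arc is bad, which contradicts Lemma \ref{l.arc}.
\end{proof}

Case (2) of Lemma \ref{l.arc} matters only for quartic surfaces. The next two lemmas deal with it.

\begin{lemma}\label{l.cyclic}
Let $X$ be a smooth quartic surface and let $\gamma \subset X$ be an irreducible curve. Assume that, for a general $\bp \in \gamma$, the tangent plane section has at $\bp$ a double point which is neither a node nor an ordinary cusp. Then, in suitable coordinates, $F = w^4 + f$ with $f$ a ternary quartic, and $\gamma = \{w = f = 0\}$.
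\end{lemma}

\begin{proof}
Near a general $\bp \in \gamma$, write $X$ in affine coordinates as $w = \varphi(x,y)$. We may assume that
$$\varphi = y^2 + \alpha x^2y + y^2 \cdot (\mbox{linear}) + (\mbox{terms of degree} \geq 4).$$
The line $\ell = \{y=w=0\}$ gives the kernel of the differential of the Gauss map, so $\gamma$ is transversal to it. The Hessian determinant $h = \varphi_{xx}\varphi_{yy} - \varphi_{xy}^2$ vanishes on $\gamma$ and has linear part $4\alpha y$. Hence $\alpha = 0$, and $\gamma$ is a multiple component of the Hessian curve $\{h = 0\}$ of $X$.

Let $[\cdot\,\cdot\,\cdot\,\cdot]$ be the symmetric 4-linear form of $F$. We use the same letters for points and for vectors representing them. For $v \in \ell$, the linear form $[\bp\bp v\,\cdot\,]$ vanishes on the tangent plane, so it is a multiple of $[\bp\bp\bp\,\cdot\,]$. Hence there is a unique $\bb \in \ell$ with $[\bp\bp\bb\,\cdot\,] = 0$. The absence of the terms $x^3$ and $x^2y$ in $\varphi$ says that $[\bp\bb\bb\,\cdot\,]$ vanishes on the tangent plane. Differentiating $[\bp\bp\bp\bb] = 0$ along $\gamma$ shows that $\dot{\bb}$ lies in the tangent plane. Differentiating $[\bp\bb\bb\bb]=0$ then gives $[\dot{\bp}\bb\bb\bb] = 0$.

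The point $\bb$ extends to a morphism on the normalization of $\gamma$. By continuity, the following hold at every point of the normalization.
\begin{itemize}
\item[(a)] $[\bp\bp\bb\,\cdot\,] = 0$. As $X$ is smooth, this implies $\bb \neq \bp$.
\item[(b)] $[\bp\bb\bb\,\cdot\,]$ is a multiple of $[\bp\bp\bp\,\cdot\,]$, and $[\bp\bb\bb\bb]=0$.
\item[(c)] $[\bb\bb\bb\,\cdot\,]$ vanishes on the tangent line to the branch of $\gamma$ at $\bp$.
\end{itemize}

We claim that $\bb$ never lies on $X$. Suppose that it does at some point. Then the line $\ell$ joining $\bp$ and $\bb$ lies on $X$. Along $\ell$, the differential of $F$ at $z\bp + x\bb$ is proportional to
$$z^3[\bp\bp\bp\,\cdot\,] + 3zx^2[\bp\bb\bb\,\cdot\,] + x^3[\bb\bb\bb\,\cdot\,].$$
It never vanishes. So by (b), the forms $[\bp\bp\bp\,\cdot\,]$ and $[\bb\bb\bb\,\cdot\,]$ are independent. By (c), the branch of $\gamma$ is tangent to $\ell$. In affine coordinates at $\bp$ with $\ell = \{y=w=0\}$, the same formula shows that $X$ is given by
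$$w = x^3y\,u(x) + y^2v(x,y), \qquad u(0) \neq 0.$$

Suppose that $v$ has order at most 1. After scaling, the initial form of the right side, for the weights $(1,3)$, $(1,2)$ or $(2,3)$ of $(x,y)$, is
$$x^3y + y^2, \qquad x^3y + xy^2 \qquad \mbox{or} \qquad x^3y + y^3.$$
The initial form of $h$ is then $12xy - 9x^4$, $-4y^2 - 9x^4$ or $36xy^2 - 9x^4$. These are square-free, so the Hessian curve is reduced at $\bp$. If $v$ has order at least 2, the lowest homogeneous part of $h$ has degree 4 and restricts on $\ell$ to $-9u(0)^2x^4$. So no branch of the Hessian curve is tangent to $\ell$. Both cases contradict the properties of $\gamma$, which proves the claim.

It follows that $\bb$ is constant. Take it as the coordinate point of a homogeneous coordinate $w$, and write $F = w^4 + w^2f_2 + wf_3 + f_4$. By (b), $\gamma$ lies in $\{w=0\}$. By (a), $f_2$ vanishes on $\gamma$ and $f_3$ is singular along $\gamma$. The curve $\gamma$ is not a line, because otherwise the tangent plane would be constant along it. So $f_3 = 0$. If $f_2 \neq 0$, then $\gamma$ is the conic $\{f_2=0\}$ and $f_4 = f_2f_2'$. Then $X$ is singular along $w = f_2 = f_2' = 0$. Therefore $f_2 = 0$.
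\end{proof}

\begin{lemma}\label{l.flip}
Let $N=3$ and $d=4$. Let $D \subset Z$ be a prime divisor with $\dim p(D) = \dim q(D) = 1$. Then $\psi$ is an isomorphism at the generic point of $D$.
\end{lemma}

\begin{proof}
Suppose not. Then an arc transversal to $D$ at a general point is bad. It belongs to case (2) of Lemma \ref{l.arc}, and not to case (1). Let $(a,b,-a)$ be its weights.

If $b \geq 0$, then (\ref{e.weight}) excludes $x_1x_2^3$ from $F_0$. So the singular point of $F_0$ is not an ordinary cusp, and Lemma \ref{l.cyclic} applies to $X$. A general tangent line of $\{f=0\}$ is a simple tangent. Hence $F_0$ is equivalent to the irreducible quartic $x^4 + y^2z^2 + y^4$. This forces $b=0$, since $x_3$ divides $F_0$ when $b>0$. If $b \leq 0$, the same argument applies to $G_0$. Thus $b=0$, and both surfaces are as in Lemma \ref{l.cyclic}.

The quartic $\Phi = x^4 + y^2z^2$ is a union of two conics tangent at two points, and its orbit is closed in the semistable locus. Its stabilizer ${\rm St} \subset {\rm GL}_3$ consists of the maps
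$$(x,y,z) \mapsto (\zeta x, \lambda y, \pm\lambda^{-1}z) \quad \mbox{and} \quad (x,y,z) \mapsto (\zeta x, \lambda z, \pm\lambda^{-1}y), \qquad \zeta^4=1.$$
A transversal slice to the orbit is formed by the quartics
$$\Phi + \kappa x^2yz + \sum_{j=2}^4 x^{4-j}(u_jz^j + v_jy^j).$$
By Luna's theorem \cite{Lu}, the slice contains a Euclidean neighborhood $\sS$ of $\Phi$, saturated for the quotient by ${\rm St}$, such that ${\rm GL}_3 \times^{\rm St} \sS$ embeds as an open subset of the space of quartics. Note that $\Phi + y^4 \in \sS$.

Take $F_0 = \Phi + y^4$. The nearby plane sections of $X$ are
$$x^4 + f(ye_1 + ze_2 + \varepsilon xe_3).$$
Here $e_1, e_2$ span a variable line near the tangent line of $\{f=0\}$, the vector $e_3$ is transversal to it, and $\varepsilon$ is one of the three local coordinates on $\sK$. By a holomorphic change of frame, we bring these sections into $\sS$. Then $u_j$ and $v_j$ become holomorphic functions on an open subset of $\sK$.

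When $\varepsilon = 0$, the section is equivalent to a quartic $\Phi + u_4z^4 + v_4y^4$ in $\sS$, so $u_3 = v_3 = 0$. The derivative of the section with respect to $\varepsilon$ contains $xz^3$, because $\{f=0\}$ is smooth. No tangent vector to the orbit of $F_0$ contains $xz^3$. Hence $u_3$ is $\varepsilon$ times a unit, and $|v_3| \leq C|u_3|$ for a constant $C$. In the same way, $|\wt{v}_3| \leq C|\wt{u}_3|$ for $\wt{X}$.

In these frames, $\psi$ belongs to ${\rm St}$ for $t \neq 0$. As $t \to 0$, we have $v_4, \wt{v}_4 \to 1$ and $u_4 \to 0$. If $\psi$ is of the first type, then $v_4 = \lambda^4\wt{v}_4$, so $\lambda$ is a unit and the arc is not bad. Thus $\psi$ is of the second type. Then $u_4 = \lambda^4\wt{v}_4$, so $\lambda \to 0$. Moreover,
$$|u_3| = |\lambda|^3|\wt{v}_3| \leq C|\lambda|^3|\wt{u}_3| = C|\lambda|^6|v_3| \leq C^2|\lambda|^6|u_3|.$$
So $\varepsilon$ vanishes identically on the arc. This is impossible for an arc transversal to $D$ at a general point.
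\end{proof}

\begin{proof}[Proof of Theorem \ref{t.hyp}]
Let $x \in \C^{N+1}$ be a general vector, and let $P$ be a general plane in $\sK_x$. Then $P$ is a general plane in $\sK$, and $S = Z_P$ is a smooth surface. By Lemma \ref{l.dimq}, $q|_S$ is generically finite. Consider the rational map
$$S \dashrightarrow \C^{N+1}, \qquad z \mapsto \psi_z(x),$$
and let $\Theta$ be its polar divisor.

Every component of $\Theta$ lies in a prime divisor $D \subset Z$ along which $\psi$ is not an isomorphism. By Lemmas \ref{l.arc} and \ref{l.flip}, either $q(D)$ is a point, or $p(D)$ is a point, or $N \geq 4$ and $\dim p(D) = 1$. In the last two cases, $P$ misses $p(D)$. So $\Theta$ is contracted by $q$, and $\Theta^2 < 0$ unless $\Theta = 0$. But the constant function $1$ and the coordinates of $\psi_z(x)$ are sections of $\sO_S(\Theta)$ without a common component. Thus $\Theta^2 \geq 0$, and so $\Theta = 0$.

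It follows that $\psi_z(x)$ is constant on $S$, hence on the irreducible variety $Z_x$. Call its value $\phi(x)$. The rational map $\phi$ is linear on a general hyperplane. Two general vectors lie in a general hyperplane, so $\phi$ is linear. It satisfies $G \circ \phi = F$, and it is invertible because $X$ is not a cone. We conclude by Lemma \ref{l.exist}.
\end{proof}

\section{Holomorphic 2-forms on families of curves on K3 surfaces}

An isomorphism between smooth plane quartics is a projective equivalence. So Theorem \ref{t.hyp} contains the case $g=3$ of Theorem \ref{t.K3}. From now on, $X, \wt{X} \subset \BP^g$ are linearly normal K3 surfaces with $g \geq 4$, and we fix a correspondence. Let $\sigma$ and $\wt{\sigma}$ be nonzero holomorphic 2-forms on $X$ and $\wt{X}$, and put $\eta = \nu^*\wt{\sigma}$.

By Lemma \ref{l.sing}, a general pencil in $\sK$ contains a stable curve with one node. So it is not isotrivial, and $q$ is not constant on its inverse image. Hence $\nu$ is dominant, even on $\sC_P$. We have $\eta \neq 0$, $\eta \wedge \eta = 0$, and ${\rm Ker}(\eta) = {\rm Ker}({\rm d}\nu)$ at a general point.

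\begin{lemma}\label{l.double}
\begin{itemize}
\item[(1)] If $|E|$ is an elliptic pencil on $X$ with $E \cdot L = 3$, then $h^0(L-E) = g-2$ and $h^0(L-2E) \leq g-4$.
\item[(2)] The hyperplane sections having a multiple component $\gamma$ with $\gamma^2 \geq 0$ form a subset of codimension at least 4 in $\sK$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) A general member of $|E|$ is a plane cubic, which gives the first equality. The sequence $0 \to \sO(-E) \to \sO^{\oplus 2} \to \sO(E) \to 0$ shows that $h^0(L-iE) - h^0(L-(i+1)E)$ is non-increasing in $i$. So if $h^0(L-2E) \geq g-3$, then $L-(g-2)E$ is effective. This divisor is nonzero and has degree $4-g \leq 0$, which is absurd.

(2) Let $\Xi$ be an irreducible family of such sections with $\dim \Xi \geq g-3$. At a general member, the tangent vectors to $\Xi$ are given by sections of $L$ vanishing on $\gamma$. So $\gamma$ lies in a plane. If $e$ is its degree, then $\gamma^2 = e(e-3)$. The Hodge index theorem gives $(e-3)(2g-2) \leq e$, so $e=3$. Then $|\gamma|$ is an elliptic pencil, and $\dim \Xi \leq h^0(L-2\gamma) \leq g-4$ by (1). This is a contradiction.
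\end{proof}

Let $P \subset \sK$ be a general linear subspace of dimension 4, and put $W = Z_P$. Let $\sC' \to \sC_P$ be a log resolution which is an isomorphism over the smooth locus. The form $\eta$ is holomorphic on $\sC'$. For a general $x \in X$, the fiber $W'_x$ of $\sC' \to X$ is a resolution of the irreducible threefold $W_x := Z_x \cap W$. Let $\Pi_x \subset P$ be the line of hyperplanes tangent to $X$ at $x$. Then $W_x$ is smooth outside $p^{-1}(\Pi_x)$.

\begin{definition}
An exceptional prime divisor $\sE \subset W'_x$ over $W_x$ is {\em active} if the restriction of $\eta$ to $\sE$ is not zero.
\end{definition}

\begin{lemma}\label{l.active}
For general $P$ and $x$, the following hold.
\begin{itemize}
\item[(1)] $\dim p^{-1}(\Pi_x) \leq 1$.
\item[(2)] Let $\Delta_x$ be the finite set of $t \in \Pi_x$ such that $A_t$ does not have a node at $x$. Then $W_x$ has canonical singularities outside $p^{-1}(\Delta_x)$, and every active divisor lies over a point of $\Delta_x$.
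\end{itemize}
\end{lemma}

\begin{proof}
If (1) fails, there is an irreducible family of dimension at least 4, dominating $X$, of pairs $(x,w) \in X \times W$ with $A_{p(w)}$ singular at $x$. The points $w$ lie in a divisor of the fourfold $W$. So $x$ moves along a multiple component of $A_{p(w)}$, and these components sweep out $X$. Then infinitely many members of $P$ are as in Lemma \ref{l.double} (2), a contradiction.

The set $\Delta_x$ is finite by Lemma \ref{l.sing} (1). Near a node of a fiber, $\sC_P$ has a local equation $uv = h(w)$ with $h \not\equiv 0$. This is a canonical singularity, of type $cA$. So a general fiber $W_x$ is canonical there too. By \cite{HM}, the exceptional divisors over canonical points are uniruled surfaces, which carry no holomorphic 2-form.
\end{proof}

\begin{proposition}\label{p.Lef}
If there is no active divisor for general $P$ and $x$, then $\eta$ is a nonzero constant multiple of $\mu^*\sigma$ on $\sC_P$.
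\end{proposition}

\begin{proof}
We first determine the restriction of $\eta$ to $W'_x$. Let $\Sigma \subset W_x$ be the locus over which $W'_x \to W_x$ is not an isomorphism, and let $\Sigma' \subset W'_x$ be its inverse image. There is an exact sequence
$$H^2(W_x, \C) \to H^2(W'_x, \C) \oplus H^2(\Sigma, \C) \to H^2(\Sigma', \C).$$
The class of $\bar{\eta}$ vanishes on each component of $\Sigma'$. By Proposition 8.2.7 of \cite{De}, it vanishes on $\Sigma'$. So it comes from $H^2(W_x, \C)$, and its image in $H^2(W'_x, \sO)$ comes from $H^2(W_x, \sO)$. Since $H$ is nef and big on $W$, Kawamata-Viehweg vanishing gives $H^3(W, \sO(-H)) = 0$. Thus $H^2(W, \sO) \to H^2(W_x, \sO)$ is onto.

Taking conjugates, we see that $\eta|_{W'_x}$ is the restriction of some $\theta \in H^0(W, \Omega^2_W)$. The class of $\eta - \rho^*\theta$ on the fibers of $\sC' \to X$ is flat in $x$. Therefore $\eta_1 := \eta - \rho^*\theta$ vanishes on all smooth fibers.

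Next we determine the 1-forms on $W'_x$. Let $S \subset W_x$ and $S' \subset W'_x$ be the inverse images of a general plane in $P \cap \sK_x$. This plane misses $\Delta_x$, so $S$ has rational singularities and $S'$ is a resolution of it. Kawamata-Viehweg vanishing on $W$ and on $W'_x$ gives
$$H^1(W, \sO) \cong H^1(S, \sO) \cong H^1(S', \sO) \cong H^1(W'_x, \sO).$$
So a basis $\{\alpha_i\}$ of $H^0(W, \Omega^1_W)$ restricts to a basis of the holomorphic 1-forms on $W'_x$. Over a dense open subset of $X$, we can therefore write
$$\eta_1 = \sum_i \mu^*\beta_i \wedge \rho^*\alpha_i + \mu^*\omega$$
with holomorphic 1-forms $\beta_i$ and a holomorphic 2-form $\omega$.

Let $\chi$ be the pull-back of the Fubini-Study form of $P$ to $W$. The push-forward $\mu_*(\eta_1 \wedge \rho^*(\bar{\alpha}_j \wedge \chi^2))$ is a closed current of type $(1,0)$ on $X$, so it is zero. The matrix of the integrals of $\sqrt{-1}\,\alpha_i \wedge \bar{\alpha}_j \wedge \chi^2$ over $W'_x$ is positive definite. Hence all the $\beta_i$ vanish. Similarly, $\mu_*(\eta_1 \wedge \rho^*\chi^3)$ is a closed current of type $(2,0)$, which shows that $\omega = c\sigma$ for a constant $c$. Thus
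$$\eta = c\,\mu^*\sigma + \rho^*\theta.$$

Let $v$ be tangent to the fiber of $\rho$ at a general point $(x,w)$. The contraction of $\mu^*\sigma$ with $v$ is a nonzero conormal vector $\xi_x \in T^*_wW$ of $W_x$. We have $c \neq 0$, since $v \notin {\rm Ker}({\rm d}\nu)$. Contracting $\eta \wedge \eta = 0$ with $v$ gives $\xi_x \wedge \theta = 0$. As $x$ runs over $A_{p(w)}$, the vectors $\xi_x$ span the 4-dimensional space $T^*_wW$. So $\theta = 0$.
\end{proof}

We will exclude active divisors by the following criterion.

\begin{lemma}\label{l.h}
Let $h$ be a nonconstant rational map from $W'_x$ to a curve, with $\eta|_{W'_x} \wedge {\rm d}h = 0$. If $h$ is constant on $\sE$, then $\sE$ is not active.
\end{lemma}

\begin{proof}
Near a general point of $\sE$, we can write $h = t^m$ in local coordinates, where $t$ is an equation of $\sE$ and $m \geq 1$. Then $\eta|_{W'_x} \wedge {\rm d}t = 0$, so $\eta$ vanishes on $\{t=0\}$.
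\end{proof}

\section{Proof of Theorem \ref{t.K3}}

We keep the notation of Section 5. Let $z \in Z$ be a general point and put $A = A_{p(z)}$. This is a canonical curve of genus $g$, and $T_zZ = V := H^0(A, K_A)$. Let $M$ be the kernel of $V \otimes \sO_A \to K_A$. Then $M_x = T_zZ_x$ for $x \in A$. So the restrictions of $\eta$ to the fibers of $\mu$ define a section
$$\tau = (\tau_x)_{x \in A} \in H^0(A, \Lambda^2M^*).$$
By Petri's theorem, either the ideal of $A$ is generated by quadrics, or $A$ is a smooth plane quintic, or $A$ is trigonal. We treat the three cases in turn.

\begin{proposition}\label{p.quadric}
If the ideal of $A$ is generated by quadrics, then there is no active divisor, after replacing $Z$ by a suitable blowup.
\end{proposition}

\begin{proof}
Here $g \geq 5$. The generation by quadrics is equivalent to the equality $H^0(A, \Lambda^2M^*) = \Lambda^2V^*$ (see \cite{GL}). So there is a rational 2-form $\theta$ on $Z$ with $\eta|_{Z_x} = \theta|_{Z_x}$ for general $x$. We may assume that $\theta \neq 0$.

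The forms ${\rm d}\theta$ and $\theta \wedge \theta$ vanish on all the hyperplanes $M_x \subset V$, whose equations span $V^*$. As $g \geq 5$, both forms are zero. So ${\rm Ker}(\theta)$ is a foliation of codimension 2.

For general $x \in A$, the kernel of $\tau_x$ is ${\rm Ker}(\theta) \cap M_x$. Thus the fiber of $\nu|_{Z_x}$ through $z$ is an algebraic subvariety of codimension 1 in the leaf through $z$. Its tangent space varies with $x \in A$, so these subvarieties sweep out an open part of the leaf. Hence general leaves are algebraic. After blowing up $Z$, they are the general fibers of a morphism $\pi: Z \to Y$ onto a surface.

An active divisor $\sE$ has an image of dimension at most 1 in $W$, by Lemma \ref{l.active} (1). So $\pi(\sE) \neq Y$. Choose a nonzero rational function on $Y$ which is regular and vanishes at the generic point of $\pi(\sE)$. Since $\theta|_{W_x} \neq 0$, the threefold $W_x$ dominates $Y$. So the pull-back $h$ of this function to $W'_x$ is nonconstant. It satisfies $\eta|_{W'_x} \wedge {\rm d}h = 0$, which contradicts Lemma \ref{l.h}.
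\end{proof}

For the other two cases, recall Theorem 7.2 of \cite{SD}. If $g \geq 5$ and the ideal of a linearly normal K3 surface is not generated by quadrics, then one of the following holds.
\begin{itemize}
\item The surface has an elliptic pencil of degree 3. It cuts out the unique $g^1_3$ on each smooth hyperplane section.
\item The smooth hyperplane sections are plane quintics. Their $g^2_5$ is cut out by a linear system of curves of genus 2 on the surface.
\end{itemize}
If $g=4$, the surface lies on a unique quadric, whose rank is 4 or 5 because the surface is smooth. The divisors of any $g^1_3$ on a smooth hyperplane section are cut out by lines on this quadric.

\begin{lemma}\label{l.trace}
Let $D$ be a reduced divisor in a $g^1_3$ on $A$, or in the $g^2_5$ if $A$ is a plane quintic. Then $\sum_{x \in D} \tau_x$ vanishes on $H^0(A, K_A - D)$.
\end{lemma}

\begin{proof}
The hyperplanes containing $D$ define a germ of submanifold $Z_D \subset Z$ at $z$, which is algebraic and has tangent space $H^0(A, K_A-D)$. The divisor $D$ spans a line or a plane, respectively. By the geometric Riemann-Roch theorem, it belongs to a $g^1_3$ or a $g^2_5$ on every curve of this family.

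We claim that the class of the cycle $\sum_{x \in D} \nu(x, z')$ in ${\rm CH}_0(\wt{X})$ does not depend on $z' \in Z_D$. If $g \geq 5$, this class is the intersection of $\wt{L}$ with a fixed divisor class on $\wt{X}$. If $g=4$, the cycle is cut out by a line on the quadric containing $\wt{X}$, and each component of the variety of these lines is rational. This proves the claim. By Mumford's theorem \cite{Mu}, the sum of the pull-backs of $\wt{\sigma}$ by the maps $\nu(x, \cdot)$, $x \in D$, then vanishes on $Z_D$.
\end{proof}

\begin{proposition}\label{p.quintic}
If $A$ is a plane quintic, then $\tau = 0$. In particular, there is no active divisor.
\end{proposition}

\begin{proof}
Let $B$ be the line bundle of the $g^2_5$, and put $U = H^0(A,B)$. Then $V = \Sym^2U$. Let $M_B$ be the kernel of $U \otimes \sO_A \to B$. Consider the sequence
$$0 \to U^* \otimes B^{-1} \to \Sym^2U^* \otimes \sO_A \to \Sym^2M_B^* \to 0.$$
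The induced map on $H^1$ of the first two terms is dual to the polarization map $\Sym^2U \otimes \Sym^2U \to U \otimes \Sym^3U$. This map is surjective, being a raising operator of $\mathfrak{sl}_2$ on a space of weight 0. Hence $H^0(A, \Sym^2M_B^*) = \Sym^2U^*$.

For $u, u' \in U$, the quadratic forms $s \mapsto \tau_x(su, su')$ on $M_{B,x}$ define a section of $\Sym^2M_B^*$. So the value $\tau_x(su, su')$ is the same at the five zeros $x$ of $s$. Lemma \ref{l.trace} then gives
$$\tau_x(su, su') = 0 \quad \mbox{for all } s \in M_{B,x} \mbox{ and } u, u' \in U.$$

Taking $u, u' \in M_{B,x}$, we see that $\tau_x$ vanishes on $\Lambda^2(\Sym^2M_{B,x})$. For fixed $u' \in U$, the trilinear form $\tau_x(s_1s_2, s_3u')$ on $M_{B,x}$ is symmetric in $s_1, s_2$ and alternating in $s_1, s_3$. So it is zero. Thus $\Sym^2M_B$ lies in the kernel of $\tau$. The quotient $M/\Sym^2M_B \cong M_B \otimes B$ has rank 2 and determinant $B$. Hence $\tau \in H^0(A, B^{-1}) = 0$.
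\end{proof}

\begin{proposition}\label{p.trigonal}
If $A$ is trigonal, then there is no active divisor, after replacing $Z$ by a suitable cover.
\end{proposition}

\begin{proof}
There are two possibilities.
\begin{itemize}
\item[(a)] A $g^1_3$ on $A$ is cut out by a pencil $|E|$ of plane cubics on $X$. This includes the case where $g=4$ and the quadric has rank 4.
\item[(b)] $g=4$ and $X$ lies on a smooth quadric $Q$. After a double cover of $Z$, we choose one of the two $g^1_3$'s rationally in $z$.
\end{itemize}
Let $D$ be a general divisor of the chosen $g^1_3$. We have $h^0(2D) = 3$. This follows from Clifford's theorem if $g \geq 5$, and from the smoothness of the quadric surface containing $A$ if $g=4$.

Let $s_0, s_1$ be a basis of $H^0(A,\sO(D))$, where $s_0$ defines $D$. Put $s_x = s_1(x)s_0 - s_0(x)s_1$. For $u, u' \in H^0(A, K_A-D)$, the assignment $x \mapsto \tau_x(s_xu, s_xu')$ is a section of $\sO(2D)$. So it is a quadratic form in $s_0(x)$ and $s_1(x)$. It follows that $\tau_x(s_0u, s_0u')$ is the same at the three points $x \in D$. By Lemma \ref{l.trace},
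\begin{equation}\label{e.iso}
\tau_x \mbox{ vanishes on the hyperplane } H^0(A, K_A-D) \subset M_x \mbox{ for } x \in D.
\end{equation}

Fix a general $x \in X$. In case (a), let $E$ be the cubic through $x$, and let $\Lambda_x$ be the pencil of lines through $x$ in the plane of $E$. In case (b), let $\Lambda_x$ be the conic of lines through $x$ on $Q$. Sending $z$ to the span of the divisor of the $g^1_3$ through $x$ defines a nonconstant rational map $h: Z_x \dashrightarrow \Lambda_x$. The tangent space to its fiber is $H^0(A, K_A-D)$. So (\ref{e.iso}) says that $\eta|_{Z_x} \wedge {\rm d}h = 0$.

Suppose that $\sE$ is an active divisor, lying over $t \in \Delta_x$. The lines in $h(\sE)$ are contained in the hyperplane $t$. By Lemma \ref{l.h}, $h$ is not constant on $\sE$. Hence $t$ contains all the lines of $\Lambda_x$. We show that $A_t$ then has a node at $x$, which contradicts $t \in \Delta_x$.

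In case (a), we have $A_t = E + C$ with $x \in C \in |L-E|$. By Lemma \ref{l.double} (1), $|L-E|$ cuts out a linear system of positive dimension on $E$. Since $x$ is general, the divisors $E+C$ with $x \in C$ form a linear subspace of codimension 4 in $\sK$, and a general such $C$ is transversal to $E$ at $x$. The general subspace $P$ meets this linear subspace in a single general point, which is $t$. So $A_t$ has a node at $x$.

In case (b), $t$ is the tangent hyperplane of $Q$ at $x$. The Hessian of $A_t$ at $x$ is the restriction of the quadratic form of $Q$ to $T_xX$. Suppose that it is degenerate for general $x$. Then $X$ has a local parametrization $x(u,v) \in \C^5$ such that $x_u$ is orthogonal to $x$, $x_u$ and $x_v$. Differentiating these relations shows that $x_{uu}$ is also orthogonal to $x$, $x_u$ and $x_v$. The orthogonal complement of these three vectors is spanned by $x$ and $x_u$. So the curves $v = {\rm const}$ are lines, which is impossible on a K3 surface.
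\end{proof}

\begin{proof}[Proof of Theorem \ref{t.K3}]
We may assume that $g \geq 4$. Take any correspondence from $X$ to $\wt{X}$. By Propositions \ref{p.quadric}, \ref{p.quintic} and \ref{p.trigonal}, we may assume that there is no active divisor. By Proposition \ref{p.Lef}, the maps $\mu$ and $\nu$ have the same general fibers on $\sC_P$. By Lemma \ref{l.restrict}, the correspondence is induced by a dominant map $\phi: X \dashrightarrow \wt{X}$.

The form $\phi^*\wt{\sigma}$ is a nonzero multiple of $\sigma$. So $\phi$ is \'etale on its domain, whose complement is finite. For general $z$, the curve $A = A_{p(z)}$ lies in this domain and is mapped isomorphically onto $\wt{A} = \wt{A}_{q(z)}$. As $\phi^{-1}(\wt{A})$ is smooth, $A$ is a connected component of its closure. Since $A$ is ample, we get $\phi^{-1}(\wt{A}) = A$. The curves $\wt{A}$ cover a dense subset of $\wt{X}$, so $\phi$ is birational.

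A birational map between K3 surfaces is an isomorphism. Here it satisfies $\phi^*\wt{L} \cong L$, so it is a projective equivalence by linear normality. We conclude by Lemma \ref{l.exist}.
\end{proof}

\end{document}
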